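\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ev}{\mathrm E}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ep}{\varepsilon}
\newcommand{\w}{\mathsf w}
\newcommand{\T}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\B}{\mathcal B}

\title{Painlev\'e I at the edge of random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limiting mean density of eigenvalues at the spectral edge of one-dimensional random band matrices of width $W$ and size $N\gg W^{6/5}$. For Hermitian matrices it is the imaginary part of the tritronqu\'ee solution of Painlev\'e I. For real symmetric matrices one adds a term given by an associated Riccati equation. This puts in closed form the edge laws that Sodin \cite{So} constructed as sums over diagrams. The starting point is an exact formula, valid at every finite width, for the density of states of the Gaussian block band matrix. We obtain it from a matrix Riccati evolution, a tool that Ram\'irez and Rider \cite{RR} used at the spiked hard edge.
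\end{abstract}

\section{Introduction}

Random band matrices interpolate between Wigner matrices and random Schr\"odinger operators. They are $N\times N$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices with independent entries that vanish beyond distance $W$ from the diagonal. Once $W\to\infty$ the global law is the semicircle, whatever the relation between $W$ and $N$. The spectral edge does depend on that relation.

Sodin \cite{So} located the transition. For $W\gg N^{5/6}$ the extreme eigenvalues have Tracy-Widom fluctuations. For $1\ll W\ll N^{5/6}$ the edge has width $W^{-4/5}$, it holds about $NW^{-6/5}$ eigenvalues, and their rescaled counting function converges to a deterministic limit. That limit takes the place of the Airy density for narrow bands. It is described in \cite{So} by a series over diagrams, with an upper bound $\exp(-cx^{5/4})$ on its tail. The exponent $5/4$ goes back to Silvestrov \cite{Si}. Liu and Zou \cite{LZ} extended the diagram description to higher dimensions and to the critical width. To our knowledge the series has not been evaluated.

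In a separate development, Fyodorov and Le Doussal \cite{FL} and Fyodorov \cite{F} expressed the density of states of a multichannel Schr\"odinger operator with white noise potential through matrix Airy integrals. These are cubic matrix models, whose double scaling limit is known to involve Painlev\'e I. Fyodorov conjectures that the resulting edge profiles describe a universal regime of random band matrices.

Here we compute the band matrix edge law in both symmetry classes, and it is indeed given by Painlev\'e I. We work with the band matrices themselves and make no use of the continuum operator.

Our use of a matrix Riccati evolution has a precedent in \cite{RR}, which builds on Bloemendal and Vir\'ag \cite{BV}. There a finite rank spike in a block banded model becomes a matrix boundary condition. Leaving that condition free turns spectral quantities into solutions of the backward equation of a matrix Riccati evolution. We use a discrete Riccati recursion for a band matrix, with a complex boundary matrix, and find that the backward operator has an explicit invariant functional.

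The rest of the introduction describes (i) the edge law, (ii) the exact formula at finite width, (iii) its degeneration to Painlev\'e I, and (iv) the passage to general band matrices.

\subsection*{The edge law}

Index $H$ by $(\mathbb Z/L\mathbb Z)\times\{1,\dots,n\}$, so that $N=nL$. Let $p$ be a symmetric probability on $\mathbb Z$, with variance $\sigma^2$ and Fourier transform $\hat p$. We assume that, for a fixed constant $C_0$ and all $|k|\le\pi$,
\begin{equation}\label{hyp}
\operatorname{supp}p\subset[-C_0\sigma,C_0\sigma],\qquad \max p\le \frac{C_0}{\sigma},\qquad 1-|\hat p(k)|\ge\frac{\min(1,\sigma^2k^2)}{C_0}.
\end{equation}
Put $S_{(j,\alpha),(j',\alpha')}=p(j-j')/n$ and $H_{xy}=\sqrt{S_{xy}}\,\xi_{xy}$, with the $\xi_{xy}=\overline{\xi_{yx}}$ independent on and above the diagonal. Off the diagonal $\ev|\xi|^2=1$, and $\xi$ is real and symmetric ($\beta=1$) or complex and rotation invariant ($\beta=2$). On the diagonal $\xi$ is real and symmetric with variance $2/\beta$. In all cases the even absolute moments are at most those of the Gaussian variable of the same type and variance.

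Let $\nu$ be the mean empirical spectral distribution of $H$. We allow $L=\infty$, meaning the limit of $\nu$ as $L\to\infty$. The effective width and the edge scale are
\[
\w=n\sigma,\qquad \ep=(3\w^2)^{-2/5}.
\]
Sodin's ensembles have $n=1$, $p$ uniform on $0<|j|\le W$, and random signs or phases as entries; then $\ep\sim W^{-4/5}$. Any profile $p(j)\propto f(j/W)$ is also allowed, if $f\ge0$ is even, compactly supported and Riemann integrable with $\int f>0$. The \emph{block band matrix} has Gaussian entries, $n=W$, and $p$ uniform on $\{-1,0,1\}$; then $\ep=(2W^2)^{-2/5}$.

Let $u$ be the tritronqu\'ee solution of Painlev\'e I, normalized by
\begin{equation}\label{PI}
u''=6(u^2-x),\qquad u(x)=\sqrt x+O(x^{-2})\quad\text{as }x\to\infty,\ \ -\tfrac{2\pi}5<\arg x<\tfrac{6\pi}5 .
\end{equation}
It exists, it is meromorphic with only double poles, and it has a full asymptotic series, uniformly in closed subsectors \cite{JK,Ka}. Let $v$ be the solution of
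\begin{equation}\label{ric}
2v'=v^2-3u,\qquad v(x)\sim-\sqrt3\,x^{1/4}\quad\text{as }x\to i\infty .
\end{equation}
Its existence and uniqueness are shown in Section \ref{sec:real}.

\begin{theorem}\label{main}
Set $u_2=u$ and $u_1=u+v'$. These functions have no poles in the closed upper half plane. If $\w\to\infty$ and $N/\w^{6/5}\to\infty$, then for $\beta=1,2$ and every real $x$,
\[
\ep^{-3/2}\,\nu\big([2+\ep x,\infty)\big)\longrightarrow\frac1\pi\int_x^\infty\Im u_\beta(t)\,dt .
\]
\end{theorem}

At $-\infty$ the density is asymptotic to $\sqrt{|x|}/\pi$, matching the semicircle. At $+\infty$ the imaginary part of $u$ is a Stokes effect. Kapaev \cite{Ka} proved that $u$ and its complex conjugate differ there by a quantity of modulus $(1+o(1))\frac{3^{1/4}}{2\sqrt\pi}x^{-1/8}\exp(-\frac{8\sqrt3}5x^{5/4})$, in our normalization. This gives the exact tail.

\begin{corollary}
For $\beta=2$ the limiting edge density is asymptotic, as $x\to+\infty$, to
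\[
\frac{3^{1/4}}{4\pi^{3/2}}\;x^{-1/8}\exp\Big(-\frac{8\sqrt3}{5}\,x^{5/4}\Big).
\]
\end{corollary}

Theorem \ref{main} concerns the mean density. We do not determine the fluctuations of the largest eigenvalue.

\subsection*{An exact formula at finite width}

Let $A_k$ and $B_k$ be independent $W\times W$ matrices, real for $\beta=1$ and complex for $\beta=2$. The $A_k$ are self-adjoint. For a real parameter $P\ge W$, their densities are proportional to
\[
e^{-\frac\beta4\tr A^2}\qquad\text{and}\qquad|\det B|^{\beta(P-W)}e^{-\frac\beta2\tr BB^*}.
\]
Let $J^{(L)}$ be the self-adjoint block tridiagonal matrix with $A_1,\dots,A_L$ on the diagonal and $B_1,\dots,B_{L-1}$ above it. At $P=W$, the matrix $J^{(L)}/\sqrt{3W}$ is the block band matrix with its two corner blocks removed, and the removal does not affect the limit $L\to\infty$. For $\Im z>0$ define, with principal powers of the eigenvalues,
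\[
\tau_{W,P}(z)=\ev\det(z-A_1)^{-\beta P/2}.
\]

\begin{theorem}\label{exact}
The function $\tau_{W,P}$ has no zeros in the upper half plane. As $L\to\infty$, the mean spectral distribution of $J^{(L)}$ converges to the probability measure $\nu_{W,P}$ given by
\[
W\int\frac{\nu_{W,P}(d\lambda)}{z-\lambda}=-\frac2\beta\,\frac{\partial^2}{\partial P\,\partial z}\log\tau_{W,P}(z).
\]
\end{theorem}

Thus an infinite band matrix is solved by one $W\times W$ GOE or GUE average. The case $W=1$ is the known density of states of the Toda Lax matrix \cite{DS,Sp}. Expanding at $z=\infty$ with $P=W$ gives an identity between counts of maps, \eqref{maps} below. That identity also follows from the bijections of Marcus and Schaeffer \cite{CMS} and of Chapuy and Do\l\k{e}ga \cite{CD}, so Theorem \ref{exact} can be viewed as an analytic form of them. It is proved in Section \ref{sec:exact}.

\subsection*{The Painlev\'e limit}

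For $\beta=2$, $\tau_{W,P}$ is a Painlev\'e IV tau function (compare \cite{FW}). Limits of matrix models to Painlev\'e I are usually established by Riemann-Hilbert methods \cite{FIK}. Here Theorem \ref{exact} makes the relevant Painlev\'e IV solution the Stieltjes transform of a positive measure. This supplies all the compactness we need.

\begin{theorem}\label{limit}
Let $m(z)=\int(z-\lambda)^{-1}\nu(d\lambda)$ for the block band matrix with $\beta=2$ and $L=\infty$. As $W\to\infty$, locally uniformly in $\Im x>0$,
\[
\ep^{-1/2}\big(1-m(2+\ep x)\big)\longrightarrow u(x).
\]
\end{theorem}

The proof occupies Section \ref{sec:PI}.

\subsection*{General band matrices}

Let $\mu$ be $\ep^{-3/2}$ times the image of $\nu|_{(0,\infty)}$ under $\lambda\mapsto(\lambda-2)/\ep$.

\begin{theorem}\label{univ}
Under the hypotheses of Theorem \ref{main}, $\mu$ converges vaguely to a measure $\rho_\beta$ that depends only on $\beta$, and no mass escapes to $+\infty$. Moreover $\LL_\beta(t)=\int e^{tx}\rho_\beta(dx)$ is finite for all $t>0$.
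\end{theorem}

This is close in spirit to \cite{So,LZ}. Since we need one statement covering both block and scalar bands, we prove it in Section \ref{sec:univ}. Theorems \ref{limit} and \ref{univ} give Theorem \ref{main} for $\beta=2$. The case $\beta=1$ is completed in Section \ref{sec:real}. It relies in addition on known asymptotics for maps on surfaces, including a theorem from Carrell's preprint \cite{Ca}.

\section{The boundary recursion}\label{sec:exact}

Fix $z$ with $\eta=\Im z>0$. We use matrices $X=\Re X+i\Im X$ whose two parts are real symmetric ($\beta=1$) or Hermitian ($\beta=2$). If $\Im X>0$ then $\Im(-X^{-1})>0$. The Riccati maps
\[
\phi_k(X)=z-A_k-B_kX^{-1}B_k^*
\]
therefore send $\{\Im X>0\}$ into $\{\Im X\ge\eta\}$. Call $f$ a \emph{test function} if it is bounded and holomorphic on $\{\Im X>\eta/2\}$. The backward operator $\T f(X)=\ev f(\phi_1(X))$ preserves this class.

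On the tube $\{\Re Z>0\}$, take the branch of $\log\det Z$ that is real on positive matrices. With $A=A_1$, define
\[
\Lambda(f)=\ev\big[f(z-A)\det(-i(z-A))^{-\beta P/2}\big].
\]

\begin{lemma}\label{inv}
For every test function, $\Lambda(\T f)=\Lambda(f)$.
\end{lemma}

\begin{proof}
Set $F(Y)=\ev f(z-A+iY)$, which is bounded and holomorphic on $\{\Re Y>-\eta/2\}$. Then $\T f(iZ)=\ev F(BZ^{-1}B^*)$. Write the law of $B$ as $e^{-\frac\beta2\tr BB^*}\omega(dB)$. For $Z>0$, the substitution $B=CZ^{1/2}$ multiplies $\omega$ by $(\det Z)^{\beta P/2}$. Hence
\begin{equation}\label{sub}
(\det Z)^{-\beta P/2}\,\ev F(BZ^{-1}B^*)=\int e^{-\frac\beta2\tr ZC^*C}F(CC^*)\,\omega(dC).
\end{equation}
Both sides are holomorphic on $\{\Re Z>0\}$, so \eqref{sub} holds there.

Take $Z=-i(z-A)$ and average over $A$. The matrices $C^*C$ and $Y=CC^*$ have the same eigenvalues, so
\[
\Lambda(\T f)=\int e^{\frac{i\beta z}2\tr Y-\frac\beta4\tr Y^2}F(Y)\,\omega(dC).
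\]
Shifting the Gaussian contour by $iY$ gives
\[
F(Y)=e^{\frac\beta4\tr Y^2}\,\ev\big[f(z-A)e^{-\frac{i\beta}2\tr AY}\big].
\]
The quadratic terms cancel, leaving
\[
\Lambda(\T f)=\ev\Big[f(z-A)\int e^{\frac{i\beta}2\tr(z-A)CC^*}\omega(dC)\Big].
\]
The measure $\omega$ is invariant under $C\mapsto C^*$. So the inner integral is $\det(-i(z-A))^{-\beta P/2}$, by \eqref{sub} with $F=1$. All integrals converge absolutely because $\eta>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
We first show that the boundary condition is forgotten. Let $J$ be the half-infinite matrix, acting on finitely supported vectors. If $\psi\in\ell^2$ solves $J\psi=z\psi$ or $J\psi=\bar z\psi$, then summation by parts gives
\[
\eta\sum_{j\le k}|\psi_j|^2\le\|B_k\|\,|\psi_k|\,|\psi_{k+1}|.
\]
Almost surely $\|B_k\|$ is bounded along a subsequence, so $\psi=0$. Thus $J$ is essentially self-adjoint.

By Schur's formula, $(\phi_1\circ\dots\circ\phi_k(X))^{-1}$ is the first diagonal block of the inverse of $z-J^{(k)}$, after $-B_kX^{-1}B_k^*$ has been added to the last block. These inverses have norm at most $1/\eta$. For finitely supported $\psi$ and large $k$, they map $(z-J)\psi$ to $\psi$. They therefore converge strongly to $(z-J)^{-1}$. Hence $\phi_1\circ\dots\circ\phi_k(X)$ converges almost surely to a matrix $X_\infty$ that does not depend on $X$. The same holds with no boundary term.

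Iterating Lemma \ref{inv} and using bounded convergence,
\begin{equation}\label{law}
\Lambda(f)=\Lambda(1)\,\ev f(X_\infty).
\end{equation}
If $\Lambda(1)=0$, then $\Lambda(e^{i\tr TX})=0$ for all $T\ge0$. This is impossible: up to a nonvanishing factor, it is the Fourier transform of a nonzero function with Gaussian decay, and so is entire in $T$ and not identically zero. Thus $\Lambda(1)=e^{i\pi\beta PW/4}\tau_{W,P}(z)\ne0$.

Now take $f=\det(-iX)^{-t}$ in \eqref{law} and differentiate at $t=0^+$:
\[
\ev\log\det(-iX_\infty)=-\frac2\beta\,\partial_P\log\Lambda(1).
\]
Block elimination writes $\log\det(-i(z-J^{(L)}))$ as a sum of $L$ terms $\log\det(-iX)$, where the $X$'s are distributed as the truncations above with no boundary term. These terms are uniformly integrable, since $\Im X\ge\eta$ and $\|X\|\le|z|+\|A\|+\|B\|^2/\eta$. So $L^{-1}\ev\log\det(-i(z-J^{(L)}))$ converges to $\ev\log\det(-iX_\infty)$, locally uniformly in $z$. Differentiating in $z$ gives convergence of the Stieltjes transforms. The measures are tight because their second moments are bounded.
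\end{proof}

\section{From Painlev\'e IV to Painlev\'e I}\label{sec:PI}

In this section $\beta=2$.

\subsection{The differential equations}

The definition of $\tau_{n,P}$ makes sense for every size $n$ and every $P>0$. Set
\[
\theta_n=\partial_z\log\tau_{n,P},\qquad s=\theta_n',\qquad g=\theta_n-\theta_{n+1},\qquad G=-\partial_P\theta_n .
\]

\begin{lemma}\label{odes}
For $n\ge2$, as identities between meromorphic functions,
\begin{gather*}
2s=g'+g(z-g)-P,\qquad gs'=s(s+P)-(s+n)g^2,\\
G'''=(z^2-12s-4n-4P)G'-zG+4s+2n .
\end{gather*}
\end{lemma}

\begin{proof}
Up to a constant, $\tau_{n,P}$ is the $n$th Hankel determinant of the weight $w(x)=x^{-P}e^{-(x-z)^2/2}$ on $\mathbb R+i$. We have $\tau_{j,P}\sim z^{-jP}$ as $z\to\infty$ in a sector around the imaginary axis. So the monic orthogonal polynomials needed below exist off a discrete set of $z$. Write their recurrence as $xq_j=q_{j+1}+\alpha_jq_j+R_jq_{j-1}$.

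Since $\partial_zw=(x-z)w$, we have the Toda equations
\[
\theta_n=\sum_{j<n}(\alpha_j-z),\qquad\alpha_j'=R_{j+1}-R_j,\qquad R_j'=R_j(\alpha_j-\alpha_{j-1}).
\]
Thus $g=z-\alpha_n$ and $R_n=s+n$. With $g_-=z-\alpha_{n-1}$, also $s'=R_n(g_--g)$.

The identities $\int(xwq_j^2)'=0$ and $\int(xwq_nq_{n-1})'=0$ read
\[
R_j+R_{j+1}=2j+1-P+\alpha_j(z-\alpha_j),\qquad zs-\theta_n=R_n(g+g_-).
\]
Combining the first with the equation for $\alpha_j'$, at $j=n$ and $j=n-1$, gives
\[
2s+P=g'+g(z-g)=-g_-'+g_-(z-g_-).
\]
This contains the first claim. It also gives $(R_ngg_-)'=(2s+P)s'$. Letting $z\to i\infty$ fixes the constant of integration, so $R_ngg_-=s(s+P)$. The second claim follows, and so does
\[
(zs-\theta_n)^2-(s')^2=4s(s+n)(s+P).
\]
Differentiate in $z$ and divide by $2s'$ to get
\[
s''=z(zs-\theta_n)-2\big(3s^2+2(n+P)s+nP\big).
\]
The third claim is the $P$-derivative of this equation.
\end{proof}

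Now take $n=P=W\ge2$ and $\delta=1/(3W)$, so that $\delta^2=\frac29\ep^{5/2}$. By Theorem \ref{exact}, $m(z)=3\sqrt\delta\,G(z/\sqrt\delta)$. Define also
\[
a(z)=3\sqrt\delta\,g(z/\sqrt\delta),\qquad b(z)=9\delta\,s(z/\sqrt\delta).
\]
For integer $n$ and $P$, writing the inverse determinant as a Gaussian integral gives
\[
\tau_{n,P}(z)=(i\pi)^{-nP}\int_{\mathbb C^{n\times P}}e^{iz\tr CC^*-\frac12\tr(CC^*)^2}dC=\tau_{P,n}(z).
\]
This is a standard duality, see \cite{De}. It shows that
\[
g=\partial_z\log\frac{\tau_{W,W}}{\tau_{W,W+1}}=-\int_W^{W+1}\partial_P\partial_z\log\tau_{W,P}\,dP .
\]
By Theorem \ref{exact}, $a$ is therefore the Stieltjes transform of a probability measure, namely the rescaled average of $\nu_{W,P}$ over $P\in[W,W+1]$. This measure is symmetric. Its variance is at most $5/3$, since $\nu_{W,P}$ has variance at most $W+2P$.

Put $F=a^2-za+1$ and $K=1+za-a^2/3$. After rescaling, the first two equations of Lemma \ref{odes} are
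\[
b=a^2+\tfrac32(\delta a'-F),\qquad3\delta ab'=(b+3)(b-a^2).
\]
Note that $b+3=\frac32(\delta a'+K)$. Eliminating $b$, and rescaling the third equation, we obtain
\begin{align}
\delta^2\big(2aa''-(a')^2\big)+2\delta a^2&=-KF,\label{PIV}\\
3\delta^2m'''&=(3z^2-8-4b)\,m'-3zm+4b+6.\label{lin}
\end{align}

\subsection{A priori bounds}

Let $m_0$ be the Stieltjes transform of the semicircle law, so that $m_0+1/m_0=z$ and $|m_0|\le1$. Any Stieltjes transform $f$ of a positive measure satisfies
\begin{equation}\label{her}
|f^{(j)}(z)|\le j!\,|\Im f(z)|\,(\Im z)^{-j},\qquad j\ge1 .
\end{equation}
The same holds for any holomorphic map of the upper half plane into its closure.

\begin{lemma}\label{apriori}
Let $e(\eta)=\delta^2\eta^{-2}+\delta\eta^{-1/2}$. There are constants $C,y_0$ such that, for large $W$ and $z=2+i\eta$ with $y_0\ep\le\eta\le1$,
\[
|a-m_0|+|m-m_0|\le Ce(\eta).
\]
\end{lemma}

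\begin{proof}
We have $F=(a-m_0)(a-1/m_0)$. Since $\Im a<0$ and $\Im(1/m_0)\ge\sqrt{\eta/2}$,
\[
|a-1/m_0|\ge|\Im a|+\sqrt{\eta/2}.
\]
Suppose that $|a|\le2$ and $|K|\ge1/7$ at some point. Then \eqref{PIV} and \eqref{her} give $|F|\le C(\delta^2\eta^{-2}|\Im a|+\delta)$, and so $|a-m_0|\le Ce(\eta)$ at that point.

At $\eta=1$ the supposition holds. Indeed $1/7\le|a|\le1$, by Jensen's inequality and the variance bound, and $|K|\ge|a|\Im(z+1/a-a/3)\ge|a|$. It also holds wherever $|a-m_0|\le1/4$, because $K=2+\frac23m_0^2$ when $a=m_0$. Since $e(\eta)=O(\sqrt\ep)$ on $[\ep,1]$, continuity in $\eta$ proves the bound for $a$ on that interval. There $|\Im a|\le C\sqrt\eta$, and the formula for $b$ gives $|b-m_0^2|\le Ce(\eta)$.

Next set $d=m-m_0$ and $k=3z^2-8-4b$. Equation \eqref{lin} is solved by $m=m_0$ when $\delta=0$ and $b=m_0^2$. In that case $k=(1-m_0^2)(3+m_0^2)/m_0^2$, which has modulus at least $c\sqrt\eta$. So the true $k$ satisfies $|k|\ge c'\sqrt\eta$ on $[y_0\ep,1]$ if $y_0$ is large. Subtracting the two equations,
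\[
kd'=3zd+3\delta^2m'''-4(b-m_0^2)(1-m_0').
\]
Using \eqref{her}, $|\Im m|\le|d|+C\sqrt\eta$ and $|m_0'|\le C\eta^{-1/2}$, we find
\[
|d'|\le C\big(\eta^{-1/2}+\delta^2\eta^{-7/2}\big)|d|+Ce(\eta)/\eta .
\]
The coefficient of $|d|$ has bounded integral over $[\ep,1]$. Gr\"onwall's inequality then gives $|d(2+i\eta)|\le C(|d(2+i)|+e(\eta))$.

It remains to show that $|d(2+i)|\le C\delta$. Let $R$ be the resolvent of the periodic matrix at $z=2+i$. Gaussian integration by parts gives $z\ev R_{xx}=1+\sum_yS_{xy}\ev R_{xx}R_{yy}$, and the Poincar\'e inequality gives $\operatorname{Var}R_{xx}\le C\max S=C\delta$. Letting $L\to\infty$ we get $|m^2-zm+1|\le C\delta$, which suffices since $|m-1/m_0|\ge1/\sqrt2$.
\end{proof}

\subsection{Identifying the limit}

\begin{lemma}\label{uniq}
Let $d$ be holomorphic and polynomially bounded on a half plane $\Im x\ge y_1>0$. If $d''=Qd$ there with $|Q(x)|\ge c|x|^{1/2}$, then $d=0$.
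\end{lemma}

\begin{proof}
Choose $j$ so that $M(y)=\sup_{\Im x\ge y}|x^{-j}d(x)|$ is finite. Cauchy's estimate for $d''$ on unit discs gives $M(y)\le Cy^{-1/2}M(y-1)$ for large $y$. So $M$ decays faster than any exponential, and $e^{-iTx}x^{-j}d(x)$ is bounded for every $T>0$. By the Phragm\'en-Lindel\"of principle, $|x^{-j}d(x)|\le M(y_1)e^{-T(\Im x-y_1)}$. Let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
The functions $\ep^{-1/2}(1-a(2+\ep x))$ and $\ep^{-1/2}(1-m(2+\ep x))$ map the upper half plane into itself. By Lemma \ref{apriori}, at $x=iy$ with $y\ge y_0$ they are within $Cy^{-2}+o(1)$ of $\sqrt{iy}$. They therefore form normal families. Let $f$ and $h$ be their respective limits along a common subsequence.

Locally uniformly in $x$ we have $F/\ep\to f^2-x$ and $K\to8/3$. The left side of \eqref{PIV}, divided by $\ep$, tends to $-\frac49f''$. Also $b=1-2\sqrt\ep f+o(\sqrt\ep)$. So \eqref{PIV} and \eqref{lin} become
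\[
f''=6(f^2-x),\qquad h'''=12fh'-6 .
\]
By \eqref{her}, $|f^2-x|\le\Im f/(3(\Im x)^2)$. Since $|f+\sqrt x|\ge\Im f$, it follows that
\[
|f(x)-\sqrt x|\le\frac1{3(\Im x)^2}.
\]
Lemma \ref{uniq}, with $d=f-u$ and $Q=6(f+u)$, gives $f=u$. Next, $d=h'-u'$ solves $d''=12ud$. It is polynomially bounded on $\Im x\ge1$, as is the derivative of any self-map of the half plane. So $h'=u'$. Finally $h(iy)-u(iy)\to0$ as $y\to\infty$, and hence $h=u$.
\end{proof}

In particular $u$ maps the upper half plane into itself. Such a function is $O(1/\Im x)$ near any real point, so $u$ has no double pole, and hence no pole, on $\mathbb R$. By Stieltjes inversion, $\mu$ converges vaguely to $\pi^{-1}\Im u(x)\,dx$ for the block band matrix. Given Theorem \ref{univ}, this identifies $\rho_2$.

\section{Universality}\label{sec:univ}

We prove Theorem \ref{univ} by studying $c_k=\int(\lambda/2)^{2k}\nu(d\lambda)$ for $k$ of order $1/\ep$. Note that $\w^{-1}=\sqrt3\,\ep^{5/4}$.

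For Gaussian entries, Wick's formula writes $4^kc_k$ as a sum over pairwise gluings of the sides of a $2k$-gon. Only orientable gluings occur if $\beta=2$. Each gluing is a rooted one-face map with $k$ edges and $k+1-2\gamma$ vertices, where $\gamma\in\frac12\mathbb Z_{\ge0}$ is its \emph{type}. Its weight is the sum of $\prod_{\rm edges}S_{xy}$ over all labelings of the vertices by indices, with one label fixed. Write $c_k=\sum_\gamma c_{k,\gamma}$ accordingly. For $\varphi\in C_c(0,\infty)$ put
\[
I_\gamma(\varphi)=\ep^{-1/2}\sum_k\varphi(\ep k)\,c_{k,\gamma}.
\]

The proof has four steps. Step 1 estimates a random walk kernel. Step 2 shows that $\sum_\gamma I_\gamma(\varphi)$ has a universal limit. Step 3 removes the Gaussian assumption, and Step 4 passes from moments to measures.

\medskip\noindent{\em Step 1: the kernel.}
Take $z=2e^{s/2}$ with $0<s\le1$, and let $r=m_0(z)^2$. Then $1-r\sim2\sqrt s$ as $s\to0$. Define
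\[
\Pi=\sum_{\ell\ge1}r^\ell S^\ell,\qquad\Pi_{(j,\alpha),(j',\alpha')}=\frac{q(j-j')}n .
\]
With $\kappa$ running over the $L$ Fourier modes (an integral if $L=\infty$),
\begin{equation}\label{four}
q(j)=rp(j)+\frac1L\sum_\kappa\frac{r^2\hat p(\kappa)^2e^{ij\kappa}}{1-r\hat p(\kappa)} .
\end{equation}
By \eqref{hyp} the denominator is at least $c(\sqrt s+\min(1,\sigma^2\kappa^2))$. By Plancherel's identity, the first term and the modes $|\kappa|\ge1/\sigma$ together contribute $O(1/\sigma)$. The other modes contribute $O(\sigma^{-1}s^{-1/4}+L^{-1}s^{-1/2})$.

Let $\ell_*=\sigma\ep^{-1/4}$. Our hypotheses say that $\ell_*\to\infty$ and $L/\ell_*\to\infty$. So for $\ep\le s\le1$,
\begin{equation}\label{norms}
\sum_y\Pi_{xy}\le Cs^{-1/2},\qquad\max_{x,y}\Pi_{xy}\le C\w^{-1}s^{-1/4}.
\end{equation}

Now let $s=\ep t$ with $t>0$ fixed, and substitute $\kappa=\kappa'/\ell_*$ in \eqref{four}. Use $\hat p(\kappa)=1-\sigma^2\kappa^2/2+O(\sigma^4\kappa^4)$, dominated convergence and Poisson summation. We get, uniformly in $|j|\le L/2$,
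\begin{equation}\label{kern}
\ell_*\sqrt\ep\,q(j)=k_t(j/\ell_*)+o(1),\qquad k_t(\xi)=\frac{e^{-2t^{1/4}|\xi|}}{2t^{1/4}} .
\end{equation}
Also $\sqrt\ep\sum_jq(j)\to1/(2\sqrt t)=\int k_t$. By Scheff\'e's lemma, \eqref{kern} holds in $L^1(d\xi)$ as well.

\medskip\noindent{\em Step 2: Gaussian entries.}
Deleting a leaf does not change the weight of a map, because $S$ is stochastic. For $\gamma\ge1$, delete leaves repeatedly to get the \emph{core}. Then suppress vertices of degree two to get the \emph{scheme}, as in \cite{CMS}. A scheme has minimal degree at least three and $E=V-1+2\gamma$ edges, so $V\le4\gamma-2$ and $E\le6\gamma-3$.

A map is recovered from its scheme by subdividing edges and placing a plane tree in each corner of the core. There are two corners per edge, and plane trees have generating function $zm_0$. So each core edge carries the factor $z^{-2}(zm_0)^2=r$. Counting maps rooted both in the map and in the scheme gives
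\begin{equation}\label{scheme}
\Phi_\gamma(s):=\sum_k\frac{c_{k,\gamma}}{2k}e^{-sk}=\sum_{\text{rooted schemes}}\frac1{2E}\sum_{\text{labelings}}\ \prod_{\rm edges}\Pi_{xy}.
\end{equation}

Fix a scheme and a spanning tree; there are $2\gamma$ edges outside the tree. Apply \eqref{kern} in $L^1$ on the tree edges and uniformly on the others. At $s=\ep t$, the sum over labelings equals
\[
(n\ell_*)^{-2\gamma}\ep^{-E/2}(D+o(1))=3^\gamma\ep^{3\gamma-E/2}(D+o(1)),
\]
where $D$ is a finite integral of a product of $k_t$'s and depends only on the scheme and $t$. As $E\le6\gamma-3$, the quantity $\ep^{-3/2}\Phi_\gamma(\ep t)$ has a universal finite limit for every $t>0$. By the continuity theorem for Laplace transforms, so does $I_\gamma(\varphi)$.

The two remaining types are explicit. First, $c_{k,0}\sim k^{-3/2}/\sqrt\pi$. Second, for $\gamma=\frac12$ the core is a cycle, and $\Phi_{1/2}=\sum_\ell r^\ell(S^\ell)_{xx}/(2\ell)$. Differentiating,
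\[
\sum_kc_{k,1/2}\,e^{-sk}=\frac{z}{\sqrt{z^2-4}}\,\Pi_{xx}.
\]
By \eqref{kern}, at $s=\ep t$ this is asymptotic to $\sqrt{3\ep/t}\;k_t(0)$. So $I_0$ and $I_{1/2}$ also have universal limits.

To sum over $\gamma$, we bound the number of rooted schemes. Each is determined by the contour word of a spanning tree with $4\gamma$ half-edges attached, a pairing of those half-edges, and a twist for each pair. This gives at most $C^\gamma\gamma^{2\gamma}$ schemes. With \eqref{norms},
\[
\Phi_\gamma(s)\le C^\gamma\gamma^{2\gamma}\,\w^{-2\gamma}s^{(3-5\gamma)/2},\qquad\ep\le s\le1 .
\]
Fix $T\ge1$. Only $\gamma\le T/(2\ep)$ contribute to $k\le T/\ep$. For such $\gamma$ with $\gamma\ge T$, choose $s=\gamma\ep/T$. Then
\begin{equation}\label{dom}
\ep^{-3/2}\sum_{k\le T/\ep}\frac{c_{k,\gamma}}{2k}\le C^\gamma\gamma^{2\gamma}\,(T/\gamma)^{(5\gamma-3)/2}.
\end{equation}
This is summable in $\gamma$. Hence $\sum_\gamma I_\gamma(\varphi)$ converges to the sum of the individual limits.

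\medskip\noindent{\em Step 3: general entries.}
Expand $\tr H^{2k}$ over closed paths. The expectation of each path lies between zero and its Gaussian value. It equals the Gaussian value if no entry is used more than twice. So the deficit in $c_k$ is at most the total weight of the Gaussian terms in which two distinct edges $e,e'$ of the map carry the same unordered pair of labels. By \eqref{dom} we may fix $\gamma$. It suffices to show that these terms contribute $o(\ep^{3/2})$ to $\sum_{t_0\le\ep k\le T}c_{k,\gamma}/(2k)$, for fixed $0<t_0<T$.

Mark $e$ and $e'$, and repeat the reduction of Step 2 without deleting or suppressing their endpoints. Let $j\le4$ be the number of these endpoints. Formula \eqref{scheme} holds for the marked schemes, with $rS$ on $e,e'$ and $\Pi$ on all other edges. Let $d$ be the number of ends of $\Pi$-edges at the marked endpoints. Counting degrees gives $2E\ge3(V-j)+4+d$, that is,
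\[
V-j\le4\gamma+2j-6-d .
\]
In particular there are finitely many marked schemes.

Take $s=\ep$. Sum over the $V-j$ unmarked labels along a spanning forest rooted at the marked endpoints. Bound each of the remaining $2\gamma+j-3$ factors $\Pi$ by $C\ep$, using \eqref{norms}. The coincidence of labels on $e,e'$ contributes at most $2\sum_yS_{xy}^2\le C\ep^{5/4}$. The total is at most
\[
C\ep^{5/4}\,\ep^{-(V-j)/2}\,\ep^{2\gamma+j-3}\le C\ep^{5/4+d/2}.
\]
This is $O(\ep^{7/4})$ if $d\ge1$.

If $d=0$, the marked scheme consists of $e$ and $e'$ alone, and its term is $O(\ep^{5/4})$ times $m_0^4$. The coefficient of $e^{-sk}$ in $m_0^4$ is $O(k^{-3/2})$. Summing over $k\ge t_0/\ep$ again gives $O(\ep^{7/4})$.

\medskip\noindent{\em Step 4: from moments to measures.}
We now know that $\ep^{-1/2}\sum_k\varphi(\ep k)c_k$ has a universal finite limit. Since $c_k\le c_{k'}+c_{k''}$ whenever $k'\le k\le k''$, averaging over $k'$ and $k''$ shows that $\ep^{-3/2}c_k$ is bounded for $\ep k$ in compact subsets of $(0,\infty)$. As $\nu$ is symmetric,
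\[
\ep^{-3/2}c_k=2\int(1+\ep x/2)^{2k}\mu(dx).
\]
So the measures $\mu$ are vaguely precompact. Comparing with the exponents $2\lfloor k/2\rfloor$ and $4k$ shows that the part of this integral over $|x|>R$ is uniformly small for large $R$. In particular no mass escapes to $+\infty$. Any limit point $\rho$ then satisfies
\begin{equation}\label{lap}
2\int\varphi(t)\int e^{tx}\rho(dx)\,dt=\sum_\gamma\lim I_\gamma(\varphi).
\end{equation}
This determines its Laplace transform, which is finite and continuous on $(0,\infty)$, and hence $\rho$ itself. Theorem \ref{univ} is proved. \qed

\section{The case $\beta=1$}\label{sec:real}

By Theorem \ref{univ} it is enough to treat the block band matrix with $L=\infty$. We use Theorem \ref{exact} to convert its moments into counts of arbitrary maps, and then sum the resulting series.

The standard Wick expansion of a Gaussian matrix integral (see \cite{GJ} for the real case) gives, as $z\to\infty$ in a sector around the imaginary axis,
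\[
\log\big(z^{\beta WP/2}\tau_{W,P}(z)\big)\sim\sum_{k\ge1}\frac\beta{4k}\,z^{-2k}\sum_{\text{maps}}P^VW^F .
\]
The inner sum is over rooted maps with $k$ edges, on orientable surfaces if $\beta=2$ and on all surfaces if $\beta=1$. Here $V$ and $F$ count vertices and faces. The expansion is locally uniform in complex $P$, so it may be differentiated in $P$ and $z$.

By Theorem \ref{exact}, the $2k$th moment of $\nu_{W,W}$ is $\sum VW^{V+F-2}$. Let $\mathfrak m_\gamma(k)$ be the number of maps with $V+F=k+2-2\gamma$. Map duality exchanges $V$ and $F$. Comparing powers of $W$, we obtain
\begin{equation}\label{maps}
c_{k,\gamma}=W^{-2\gamma}\,12^{-k}\;\frac{k+2-2\gamma}2\;\mathfrak m_\gamma(k).
\end{equation}

We use two known results. First, Bender and Canfield \cite{BC} proved that the numbers of rooted maps with $k$ edges on the orientable and the non-orientable surface of Euler characteristic $2-2\gamma$ are asymptotic to $t_\gamma k^{5(\gamma-1)/2}12^k$ and $p_\gamma k^{5(\gamma-1)/2}12^k$, respectively. Second, let
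\[
\hat u=\sum_{j\ge0}\mathsf u_jx^{(1-5j)/2},\qquad\hat v=\sum_{j\ge0}\mathsf v_jx^{(1-5j)/4},\qquad\mathsf u_0=1,\quad\mathsf v_0=-\sqrt3,
\]
be the formal solutions of the equations in \eqref{PI} and \eqref{ric}. Then
\[
2^{j-2}\,t_j=-\frac{\mathsf u_j}{\Gamma(\frac{5j-1}2)},\qquad2^{(j-3)/2}\,p_{(j+1)/2}=\frac{\mathsf v_j}{\Gamma(\frac{5j-1}4)} .
\]
The first formula is from \cite{BGR,GLM}. The second was conjectured by Garoufalidis and Mari\~no \cite{GM}, following work on unoriented random surfaces \cite{BN}, and proved by Carrell \cite{Ca}.

Insert these in \eqref{maps} and \eqref{lap}, with $W^{-2}=2\ep^{5/2}$. Writing $\LL_*=\LL_1-\LL_2$, we get
\begin{equation}\label{series}
\LL_2(t)=-\sum_{j\ge0}\frac{\mathsf u_j\,t^{(5j-3)/2}}{\Gamma(\frac{5j-1}2)},\qquad\LL_*(t)=\sum_{j\ge0}\frac{\mathsf v_j\,t^{(5j-1)/4}}{\Gamma(\frac{5j-1}4)} .
\end{equation}
Both series have positive terms and converge for all $t>0$. So they converge absolutely for all complex $t\ne0$.

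\begin{proof}[Proof of Theorem \ref{main} for $\beta=1$]
Since $\LL_\beta(t)=O(t^{-3/2})$ at zero, $\rho_\beta([-R,\infty))=O(R^{3/2})$. So $\rho_\beta$ is tempered. Its Fourier transform is the limit of $\LL_\beta(r-is)$ as $r\downarrow0$, in the sense of tempered distributions in $s$. For $s>0$ it is thus given by \eqref{series} at $t=-is$.

Define $\B$ on formal series term by term, by
\[
\B(x^{-\alpha})=e^{-i\pi\alpha/2}\,s_+^{\alpha-1}/\Gamma(\alpha).
\]
The right side is a Riemann-Liouville distribution on $[0,\infty)$, and its pairing with $e^{isx}$ is $x^{-\alpha}$ for $\Im x>0$. The map $\B$ turns products into convolutions and $d/dx$ into multiplication by $is$. By \eqref{series}, the series $\B\hat u$ and $\B\hat v$ converge absolutely and locally uniformly, apart from their first terms. We may therefore convolve term by term to get
\begin{equation}\label{conv}
2is\,\B\hat v=\B\hat v*\B\hat v-3\,\B\hat u .
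\end{equation}
On $s>0$ we have $\B\hat u=i\LL_2(-is)$ and $s\,\B\hat v=\LL_*(-is)$, so both distributions are tempered. Let $\mathcal U(x)$ and $\mathcal V(x)$ be their pairings with $e^{isx}$. These are holomorphic for $\Im x>0$, and by \eqref{conv} they satisfy $2\mathcal V'=\mathcal V^2-3\mathcal U$. By Watson's lemma they have the asymptotic series $\hat u$ and $\hat v$ as $x\to i\infty$.

For $r>0$, Fubini's theorem gives
\begin{align*}
\int\frac{e^{r\xi}\rho_2(d\xi)}{(\xi-x)^2}&=-\int_0^\infty se^{isx}\LL_2(r-is)\,ds,\\
\int\frac{e^{r\xi}(\rho_1-\rho_2)(d\xi)}{\xi-x}&=i\int_0^\infty e^{isx}\LL_*(r-is)\,ds .
\end{align*}
Let $r\downarrow0$. Near $s=0$ the integrands on the right are dominated by $Cs^{-1/2}$, by \eqref{series}. Away from zero, use a smooth cutoff and the convergence of tempered distributions. The right sides tend to $\mathcal U'(x)$ and $\mathcal V'(x)$.

The first left side tends to $u'(x)$, by the case $\beta=2$. As $\mathcal U$ and $u$ have the same asymptotic series, $\mathcal U=u$. Thus $\mathcal V$ solves \eqref{ric}. It is the only solution. Indeed, the difference $d$ of two solutions satisfies $d'/d\sim-\sqrt3\,x^{1/4}$ unless it vanishes identically, and would then grow exponentially along the imaginary axis, since $\cos(5\pi/8)<0$. So $\mathcal V=v$.

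Taking imaginary parts in the second identity, we conclude that
\[
\int\Im\frac1{\xi-x}\,\rho_1(d\xi)=\Im\big(u(x)+v'(x)\big),\qquad\Im x>0 .
\]
Hence $u+v'$ maps the upper half plane into itself. As a solution of a Riccati equation, $v$ extends meromorphically across $\mathbb R$, with at most simple poles. A real pole would give $u+v'$ a double pole, which is impossible for such a map. Stieltjes inversion now gives $\rho_1(dx)=\pi^{-1}\Im(u+v')(x)\,dx$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BC} E. Bender and E. R. Canfield. The asymptotic number of rooted maps on a surface. \emph{J. Combin. Theory Ser. A} 43 (1986).
\bibitem{BGR} E. Bender, Z. Gao and L. B. Richmond. The map asymptotics constant $t_g$. \emph{Electron. J. Combin.} 15 (2008).
\bibitem{BV} A. Bloemendal and B. Vir\'ag. Limits of spiked random matrices II. \emph{Ann. Probab.} 44 (2016).
\bibitem{BN} E. Br\'ezin and H. Neuberger. Multicritical points of unoriented random surfaces. \emph{Nuclear Phys. B} 350 (1991).
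\bibitem{Ca} S. R. Carrell. The non-orientable map asymptotics constant $p_g$. arXiv:1406.1760.
\bibitem{CD} G. Chapuy and M. Do\l\k{e}ga. A bijection for rooted maps on general surfaces. \emph{J. Combin. Theory Ser. A} 145 (2017).
\bibitem{CMS} G. Chapuy, M. Marcus and G. Schaeffer. A bijection for rooted maps on orientable surfaces. \emph{SIAM J. Discrete Math.} 23 (2009).
\bibitem{De} P. Desrosiers. Duality in random matrix ensembles for all $\beta$. \emph{Nuclear Phys. B} 817 (2009).
\bibitem{DS} T. K. Duy and T. Shirai. The mean spectral measures of random Jacobi matrices related to Gaussian beta ensembles. \emph{Electron. Commun. Probab.} 20 (2015).
\bibitem{FIK} A. Fokas, A. Its and A. Kitaev. The isomonodromy approach to matrix models in 2D quantum gravity. \emph{Comm. Math. Phys.} 147 (1992).
\bibitem{FW} P. Forrester and N. Witte. Application of the $\tau$-function theory of Painlev\'e equations to random matrices: PIV, PII and the GUE. \emph{Comm. Math. Phys.} 219 (2001).
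\bibitem{F} Y. Fyodorov. The $N$-channel white-noise Schr\"odinger operator in all three Dyson classes. I. arXiv:2611.21067.
\bibitem{FL} Y. Fyodorov and P. Le Doussal. Exact spectral integrability of a finite-channel random Schr\"odinger operator: from fermionization of the Dyson-Riccati gas to Kontsevich integral. arXiv:2610.27154.
\bibitem{GLM} S. Garoufalidis, T. L\^e and M. Mari\~no. Analyticity of the free energy of a closed 3-manifold. \emph{SIGMA} 4 (2008).
\bibitem{GM} S. Garoufalidis and M. Mari\~no. Universality and asymptotics of graph counting problems in non-orientable surfaces. \emph{J. Combin. Theory Ser. A} 117 (2010).
\bibitem{GJ} I. Goulden and D. Jackson. Maps in locally orientable surfaces and integrals over real symmetric surfaces. \emph{Canad. J. Math.} 49 (1997).
\bibitem{JK} N. Joshi and A. Kitaev. On Boutroux's tritronqu\'ee solutions of the first Painlev\'e equation. \emph{Stud. Appl. Math.} 107 (2001).
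\bibitem{Ka} A. Kapaev. Quasi-linear Stokes phenomenon for the Painlev\'e first equation. \emph{J. Phys. A} 37 (2004).
\bibitem{LZ} D.-Z. Liu and G. Zou. Edge statistics for random band matrices. arXiv:2401.00492.
\bibitem{RR} J. Ram\'irez and B. Rider. Spiking the random matrix hard edge. \emph{Probab. Theory Related Fields} 169 (2017).
\bibitem{Si} P. Silvestrov. Summing graphs for random band matrices. \emph{Phys. Rev. E} 55 (1997).
\bibitem{So} S. Sodin. The spectral edge of some random band matrices. \emph{Ann. of Math.} 172 (2010).
\bibitem{Sp} H. Spohn. Generalized Gibbs ensembles of the classical Toda chain. \emph{J. Stat. Phys.} 180 (2020).
\end{thebibliography}

\end{document}
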